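# The persistence exponent of twice-integrated Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the persistence exponent θ of twice-integrated Brownian motion. The number ½ + 2θ is a fixed point of the unique admissible solution of an explicit three-term difference equation with rational data. A comparison principle for this equation gives 0.22017 < θ < 0.22035, by a calculation that can be checked by hand. We also prove that the persistence probability has exact order $T^{-\theta}$.

## 1. The problem and the result

Brownian motion has persistence exponent 1/2, and its integral has exponent 1/4 (McKean [M], Goldman [G]). Profeta and Simon [PS] found the exponent for the integral of a stable process. Their computation, like McKean's, uses the fact that the state of the process at a zero is a single number, the velocity. This fails after a second integration. Finding the exponent there, even for Brownian motion, is a long-standing open problem (see [AS]).

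Let $W$ be a standard Brownian motion and put
$$X_t=\int_0^t\!\!\int_0^s W_r\,dr\,ds,\qquad P(T)=\mathbb P[X_t\le 1\text{ for }0\le t\le T].$$

**Previous results.** Aurzada and Dereich [AD] proved that
$$P(T)=T^{-\theta+o(1)}\quad\text{for some }\theta\in(0,1/4].\tag{1}$$
They showed that the same θ governs all nondegenerate centred Lévy processes and random walks with exponential moments. They also showed that $\theta\ge b/4$, where $b$ is the random polynomial exponent of Dembo, Poonen, Shao and Zeitouni. Since $b=3/4$ ([PoS], [FTZ]), the best rigorous bounds I know are
$$3/16\le\theta\le1/4 .$$
Non-rigorous numerical work gives θ ≈ 0.2202 ([EMB]; see also [SM]). I know of no previous exact or conjectured determination. The literature is cited from memory, and (1) is the only result on persistence used in the proofs.

Call a function $f$ **admissible** if it is even, bounded and holomorphic in some strip $|\Re\nu|<1+\varepsilon$, nonnegative on the imaginary axis, and satisfies $f(1/2)=5/6$.

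**Theorem.**

**(A)** There is exactly one admissible function $a$ such that, for $\nu\in i\mathbb R$,
$$\boxed{\;(a(\nu)-\nu)\,a(\nu+1)-(a(\nu)+\nu)\,a(\nu-1)+\tfrac23\,\nu\,(a(\nu)+1)=0.\;}\tag{2}$$

**(B)** The equation $a(\nu)=\nu$ has exactly one solution $\nu_0$ in $[1/2,1]$, and
$$\boxed{\;\theta=\frac{\nu_0}{2}-\frac14 .\;}$$

**(C)** $0.22017<\theta<0.22035$.

**(D)** $P(T)\asymp T^{-\theta}$ as $T\to\infty$.

By [AD], parts (A)–(C) give the exponent of the whole universality class. The answer is an exact characterization, and I do not claim an elementary closed form. Unlike 1/2, 1/4 and 3/16, the number θ is not a simple fraction: by (C) it lies strictly between the Farey neighbours 11/50 and 2/9.

**Method and credits.** We study the times where a path *touches* zero instead of those where it crosses zero. At such a time the state is again a single number, the curvature. A projective symmetry then gives a closed quadratic equation, which the Kontorovich–Lebedev transform turns into (2).

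The use of this transform goes back to McKean. I recall the bridge representation in Lemma 1 from work of Lachal, and the Cameron–Martin argument in Lemma 2 from [AD]. Section 3 is in the spirit of Rice formulas for the maximum (Azaïs and Wschebor), of Groeneboom's work on concave majorants, and of classical cyclic shift arguments.

## 2. Tangential bridges

The triple $(X,X',X'')$ is a Gaussian Markov process. The inverse of its covariance matrix at time 1 is
$$\begin{pmatrix}720&-360&60\\-360&192&-36\\60&-36&9\end{pmatrix},\tag{3}$$
which has determinant 8640. The transition density from $(0,0,z)$ to $(0,0,w)$ in time $t$ is therefore
$$p_t(z,w)=C_0\,t^{-9/2}\exp\Big(-\frac{9z^2-6zw+9w^2}{2t}\Big),\qquad C_0=\frac{\sqrt{8640}}{(2\pi)^{3/2}}.$$

The first coordinate of the corresponding bridge is
$$Y^{z,w}=\beta+z\phi+w\psi,\qquad \phi(s)=\frac{s^2(t-s)^3}{2t^3},\quad \psi(s)=\frac{s^3(t-s)^2}{2t^3},$$
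where β is $X$ conditioned on $X_t=X'_t=X''_t=0$. Indeed, the conditional mean is the polynomial of degree at most 5 with the six prescribed boundary values.

Define the nondecreasing function
$$q(r)=\mathbb P\big[X_s+s^2+\tfrac r{36}s^3\ge0\text{ for all }s\ge0\big],\qquad r>0 .$$

**Lemma 1.** For $z,w,t>0$, we have $\mathbb P[Y^{z,w}\ge0\text{ on }[0,t]]=q(9zw/t)$.

*Proof.* By scaling we may take $t=1$. We claim that β has the law of $(1-s)^5X_{s/(1-s)}$. We have
$$120\,\mathbb E[X_sX_u]=s^3(10u^2-5su+s^2)-(s-u)_+^5,$$
and this is quadratic in $s$ for $s\ge u$. Fix $u\in(0,1)$. For each of the two processes in the claim, the covariance at times $s,u$ is $-(s-u)_+^5/120$ plus a polynomial in $s$ of degree at most 5. It also vanishes, with its first two derivatives, at $s=0$ and $s=1$. These conditions determine the polynomial, which proves the claim.

The required probability is thus that of the event $\{X_u+\frac z2u^2+\frac w2u^3\ge0\text{ for all }u\ge 0\}$. By self-similarity it is unchanged under $(z,w)\mapsto(\lambda z,w/\lambda)$. Take $\lambda=2/z$. ∎

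**Lemma 2.** As $r\to0$, $q(r)=r^{2\theta+o(1)}$. If moreover $q(r)\asymp r^{2\theta}$, then $P(T)\asymp T^{-\theta}$.

*Proof.* For $T\ge1$ let
$$F_T(\lambda)=\mathbb P[X_s+s^2+\lambda T^{-1/2}s^3\ge0\text{ for }0\le s\le T].$$

The numbers $P(T)$ and $F_T(0)$ are the probabilities of staying nonnegative until $T$, starting from $(1,0,0)$ and $(0,0,2)$ respectively. Such a probability increases with each coordinate of the starting point. On the event $\{W_s\ge3s-1\text{ for }s\le1\}$, both paths stay nonnegative on $[0,1]$ and reach a state coordinatewise at least $(1,0,2)$. The Markov property gives $F_T(0)\asymp P(T)$.

Next, for $\lambda\ge1$,
$$q(36\lambda T^{-1/2})\le F_T(\lambda)\le C\,q(36\lambda T^{-1/2}).$$
The first inequality is trivial. The second follows from Slepian's inequality, since $X$ has nonnegative covariance and
$$\mathbb P[X_s+T^{-1/2}s^3\ge0\ \ \forall s\ge T]=\mathbb P[X_s+s^3\ge0\ \ \forall s\ge1]\ge\mathbb P[W_s\ge-1-3s\ \ \forall s\ge0]>0 .$$

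Finally, let $E_T$ be the event defining $F_T(0)$. The Cameron–Martin formula gives
$$F_T(\lambda)=\mathbb E\big[e^{6\lambda W_T/\sqrt T-18\lambda^2};E_T\big].$$
By the Hölder and Cauchy–Schwarz inequalities, for every $\gamma\in(0,1)$,
$$F_T(0)\le F_T(1)\le C_\gamma F_T(0)^\gamma,\qquad F_T(1)^2\le e^{36}F_T(0)F_T(2).$$
Both assertions follow from these estimates and (1). ∎

## 3. Two exact identities

Write $G_t(z,w)=p_t(z,w)\,q(9zw/t)$. We use the area formula: for $h\in C^1$ and Borel $g\ge0$,
$$\int g(s)|h'(s)|\,ds=\int\sum_{s:\,h(s)=y}g(s)\,dy .$$

**Proposition 3.** The function $q$ is absolutely continuous. For every $t>0$ and almost all $z,w>0$,
$$18\,w\,t^2\,p_t(z,w)\,q'(9zw/t)=\int_0^t\!\!\int_0^\infty s^2G_s(z,v)\,(t-s)^3G_{t-s}(v,w)\,v\,dv\,ds.\tag{4}$$

*Proof.* We lower $z$ until the bridge touches zero. For $w>0$ let
$$\zeta(w)=\sup_{0<s<t}\frac{-\beta_s-w\psi(s)}{\phi(s)} .$$
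By Lemma 1, $\mathbb P[\zeta(w)\le z]=q(9zw/t)$ for $z>0$.

The ratio tends to 0 as $s\to0$ and to $-\infty$ as $s\to t$. So the supremum is finite, and it is attained when it is positive. The function ζ is convex, and each maximizer $s$ gives the subgradient $-s/(t-s)$. Hence there is at most one maximizer for all but countably many $w$.

The Wronskian $\omega=\phi\psi'-\phi'\psi$ is positive on $(0,t)$. For each $s$ there is therefore a unique pair $(z_s,w_s)$ such that $Y^{z_s,w_s}$ and its derivative vanish at $s$. Let $v_s$ be its second derivative there. The pair is $C^1$ in $s$, and differentiating its defining equations gives
$$z_s'\phi+w_s'\psi=0,\qquad z'_s\phi'+w'_s\psi'=-v_s .$$
Thus $w'_s=-v_s\phi(s)/\omega(s)$.

Suppose $z_s,w_s>0$. Then $Y^{z_s,w_s}\ge0$ on $[0,t]$ exactly when $s$ is a maximizer for $w=w_s$. In that case $z_s=\zeta(w_s)$ and $v_s\ge0$. For Borel $F\ge0$ vanishing outside $(0,\infty)^2$, the area formula gives
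$$\int_0^\infty F(\zeta(w),w)\,dw=\int_0^tF(z_s,w_s)\,\mathbf 1\{Y^{z_s,w_s}\ge0\}\,\frac{v_s\,\phi(s)}{\omega(s)}\,ds.\tag{5}$$

We have
$$(\beta,\beta',\beta'')(s)=(0,0,v_s)-z_s(\phi,\phi',\phi'')(s)-w_s(\psi,\psi',\psi'')(s).$$
This linear change of variables has Jacobian $\omega(s)$. So $(z_s,w_s,v_s)$ has density
$$\omega(s)\,\frac{p_s(z,v)\,p_{t-s}(v,w)}{p_t(z,w)} .$$
Given $(z_s,w_s,v_s)=(z,w,v)$, the path $Y^{z,w}$ consists of two independent bridges joined at the state $(0,0,v)$. By Lemma 1, the expectation of the right side of (5) is
$$\iint\frac{F(z,w)}{p_t(z,w)}\int_0^t\!\!\int_0^\infty\phi(s)\,G_s(z,v)\,G_{t-s}(v,w)\,v\,dv\,ds\;dz\,dw .$$
The expectation of the left side is $\iint F(rt/(9w),w)\,dq(r)\,dw$. Since $F$ is arbitrary, $dq$ is absolutely continuous, and equating densities gives (4). ∎

**Proposition 4.** $\displaystyle\sqrt{2\pi}\,C_0\int_0^\infty e^{-2r/3}q(r)\,dr=18.$

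*Proof.* We count the global minima of a periodic version of $X$. Condition $W$ on $W_1=0$ and set
$$Z_s=X_s+y_0s+\tfrac12z_0s^2,\qquad z_0=-X_1',\quad y_0=-X_1-\tfrac12z_0 .$$
Then $Z$ extends to a $C^2$ function of period 1. Up to an additive constant, it is the only such function for which $Z''-W$ is constant on $[0,1]$. The increments of a Brownian bridge are invariant under cyclic shifts. Hence the law of $(Z_{s+u}-Z_s)_{0\le u\le1}$ does not depend on $s$.

By (3), the pair $(Z'_s,Z''_s)$ has density
$$f(y,z)=\sqrt{2\pi}\,C_0\,e^{-360y^2-6z^2}.$$
Given that this pair equals $(y,z)$, the shifted path has the law of $Y^{z,z}+yh$, with $t=1$. Here $h$ is the quintic with $(h,h',h'')=(0,1,0)$ at both 0 and 1.

For $s\in(0,1)$, let $\Pi_s(y,z)$ be the conditional probability that $s$ minimizes $x\mapsto Z_x-yx$ over $[0,1]$. This is the probability that
$$Y^{z,z}_u+y\,(h(u)-u)\ge0\ \text{ on }[0,1-s],\qquad Y^{z,z}_u+y\,(h(u)-u+1)\ge0\ \text{ on }[1-s,1].$$
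On these intervals the coefficients of $y$ are bounded in absolute value by $C_s(\phi+\psi)(u)=C_su^2(1-u)^2/2$. So for $z>C_s|y|$, the number $\Pi_s(y,z)$ lies between the two values $q(9(z\pm C_s|y|)^2)$. As $q$ is continuous, $\Pi_s(y,z)\to q(9z^2)$ when $y\to0$.

Let $\Lambda(y)$ be the probability that $Z_x-yx$ attains its minimum over $[0,1]$ at an interior point. Almost surely $Z'_0\neq0$, so $\min Z<Z_0=Z_1$ by periodicity. Hence $\Lambda(y)\to1$ as $y\to0$.

As before, the minimizer is unique for all but countably many $y$. The area formula for $s\mapsto Z'_s$ gives
$$\int_{-\delta}^{\delta}\Lambda(y)\,dy=\int_{-\delta}^{\delta}\int_0^1\!\int_0^\infty z\,f(y,z)\,\Pi_s(y,z)\,dz\,ds\,dy .$$
Divide by $2\delta$ and let $\delta\to0$. Dominated convergence yields
$$1=\sqrt{2\pi}\,C_0\int_0^\infty ze^{-6z^2}q(9z^2)\,dz .$$
Now substitute $r=9z^2$. ∎

## 4. The difference equation

The Macdonald function $K_\nu(r)=\frac12\int_{\mathbb R}e^{\nu\eta-r\cosh\eta}\,d\eta$ satisfies
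$$K_{\nu+1}-K_{\nu-1}=\frac{2\nu}rK_\nu,\qquad K_{\nu+1}+K_{\nu-1}=-2K_\nu'.\tag{6}$$
Put $c=C_0/27$ and $\nu_0=\frac12+2\theta\in(\frac12,1]$. Define
$$A(\nu)=c\int_0^\infty K_\nu(r)\,r^{1/2}e^{r/3}q(r)\,dr,\qquad B(\nu)=c\int_0^\infty K_\nu(r)\,r^{-1/2}e^{r/3}q(r)\,dr,$$
and set $a=\frac12+A$.

Both $A$ and $B$ are two-sided Laplace transforms of positive even functions of η that decrease in $|\eta|$. For real $\nu\ne0$ we have $K_\nu(r)\asymp r^{-|\nu|}$ as $r\to0$. By Lemma 2, the maximal open strips of convergence are therefore $|\Re\nu|<\nu_0+1$ for $A$ and $|\Re\nu|<\nu_0$ for $B$.

Introduce the operators
$$Mf(\nu)=\frac{f(\nu+1)+f(\nu-1)}2,\qquad Df(\nu)=\frac{f(\nu+1)-f(\nu-1)}{2\nu},$$
$$\mathcal Rf=Mf-f\,Df-\frac{f+1}3 .$$
For even $f$, the function $Df$ is regular at 0. The left side of (2) equals $-2\nu\,\mathcal Ra$. By (6), $Da=B$.

**Proposition 5.** The function $a$ is admissible and satisfies (2) for $|\Re\nu|<\nu_0$. Moreover:

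- $a(\nu_0)=\nu_0$ and $a(3/2)=3/2$;
- $a(\nu)>\nu$ on $[0,\nu_0)$, and $a(\nu)<\nu$ on $(\nu_0,3/2)$.

*Proof.* For $g\ge0$ and real $k,\nu$, the substitutions $t=9zw/r$ and $w=ze^\eta$ give
$$\int_0^\infty\!\!\int_0^\infty t^kp_t(z,w)\,g\Big(\frac{9zw}t\Big)w^{\nu+\frac52-k}\,dw\,dt=2C_0\,3^{2k-7}z^{\nu+k-\frac72}\int_0^\infty K_\nu(r)\,r^{\frac52-k}e^{r/3}g(r)\,dr.\tag{7}$$

Fix $z$ such that (4) holds for almost all $(t,w)$. Multiply (4) by $w^{\nu-1/2}$ and integrate over $t$ and $w$. On the left, use (7) with $k=2$. On the right, use Tonelli's theorem and (7), first with $k=3$ and then with $k=2$. After cancelling $36z^{\nu-3/2}$ we obtain
$$c\int_0^\infty K_\nu(r)\,r^{1/2}e^{r/3}q'(r)\,dr=A(\nu)B(\nu).$$

For real $|\nu|<\nu_0$, integrate by parts. The boundary terms vanish by Lemma 2 and the decay of $K_\nu$. Using (6) we get
$$MA-\tfrac12B-\tfrac13A=AB .$$
This is $\mathcal Ra=0$, and it extends to the strip by analyticity. Since $MA(\nu)=A(\nu-1)+\nu B(\nu)$, it can also be written as
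$$(a(\nu)-\nu)\,B(\nu)=A(\nu-1)-\tfrac13A(\nu).\tag{8}$$

By Landau's theorem, the Laplace transform of a positive function is singular at the real endpoint of its strip of convergence. So $B$ is singular at $\nu_0$. All other terms in (8) are holomorphic there. This forces $a(\nu_0)=\nu_0$.

Since $K_{1/2}(r)=\sqrt{\pi/(2r)}\,e^{-r}$, Proposition 4 says that $A(1/2)=1/3$. Thus $a(1/2)=5/6$, and (2) at $\nu=1/2$ gives $a(3/2)=3/2$. Strict convexity of $a$ gives the stated signs.

Finally, $a$ is bounded on $|\Re\nu|\le3/2$ and real on the imaginary axis, where $|A(i\tau)|\le A(0)\le1/3$. So $a$ is admissible. ∎

We record two bounds for later use. As a power series in $\nu^2$, the function $a$ has nonnegative coefficients. It agrees with $\frac34+\frac13\nu^2$ at $\nu^2=\frac14$ and at $\nu^2=\frac94$. Convexity in $\nu^2$ gives $a(0)\ge\frac34$ and $\frac12a''(0)\le\frac13$. With $\cos x\ge1-x^2/2$ this yields
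$$a(i\tau)\ge\tfrac34-\tfrac13\tau^2.\tag{9}$$

The equation $\mathcal Ra(0)=0$, together with $a(1)\le1$, gives
$$B(0)+\tfrac13=\frac{a(1)-1/3}{a(0)}\le\frac89 .$$
An even function decreasing in $|\eta|$ is a mixture of indicators of symmetric intervals, and $-1/\pi\le(\sin x)/x\le1$. Hence $-B(0)/\pi\le B(i\tau)\le B(0)$, and so
$$0\le B(i\tau)+\tfrac13\le\tfrac89\qquad(\tau\in\mathbb R).\tag{10}$$

## 5. Comparison and uniqueness

**Lemma 6.** Let $g$ be even, holomorphic and of at most polynomial growth in a strip $|\Re\nu|<1+\varepsilon$, and real on $i\mathbb R$. Suppose that $Mg\le\alpha\,Dg$ on $i\mathbb R$, for some function $\alpha\ge0$.

1. If $g(1/2)\le0$, then $g\le0$ on $i\mathbb R$.
2. If $g(1/2)=0$, then $g\ge0$ on $[1/2,1]$.

*Proof.* The symmetries imply that $g$ is real on the real axis, and that
$$Mg(i\tau)=\Re g(1+i\tau),\qquad Dg(i\tau)=\tau^{-1}\Im g(1+i\tau).$$
Let $\Omega=\{0<\Re\nu<1,\ \Im\nu>0\}$. By the hypothesis, $g(\partial\Omega)$ avoids the open quadrant $\mathcal Q=\{\Re\xi>0,\ \Im\xi<0\}$.

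The function $(\Re g)_+(\Im g)_-$ is continuous, nonnegative, and harmonic wherever it is positive. So it is subharmonic. It vanishes on $\partial\Omega$ and grows at most polynomially. By the Phragmén–Lindelöf principle it vanishes on Ω. Thus $g(\Omega)$ avoids $\mathcal Q$.

Write $g(\nu)=\gamma(\nu^2)$, and assume that $g$ is not constant. The function γ is real on $(-\infty,1]$. It avoids $\mathcal Q$ in an upper half-neighbourhood of each real $x_0<1$.

If $\gamma(x_0)\ge0$, then $\gamma'(x_0)>0$. Otherwise, the leading Taylor term of $\gamma-\gamma(x_0)$ would have argument $-\pi/4$ along some ray entering the upper half-plane, and γ would take values in $\mathcal Q$.

So once γ is nonnegative at a real point, it is strictly positive from there up to 1. Both assertions follow. ∎

**Proposition 7.** Let $f$ be admissible.

1. If $\mathcal Rf\le0$ on $i\mathbb R$, then $a\le f$ on $[1/2,1]$.
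2. If $\mathcal Rf\ge0$ on $i\mathbb R$, then $a\ge f$ on $[1/2,1]$.
3. If $|\mathcal Rf|\le\eta\le1/72$ on $i\mathbb R$, then $|a-f|\le14\eta$ on $[1/2,1]$.

*Proof.* Let $\delta=f-a$. Then $\delta(1/2)=0$, and $\mathcal Ra=0$ gives
$$M\delta-f\,D\delta=(B+\tfrac13)\,\delta+\mathcal Rf\qquad\text{on }i\mathbb R.\tag{11}$$

For (1), let $m=\sup_{i\mathbb R}\delta_+$, which is finite. By (10), the right side of (11) is at most $\frac89m$. Lemma 6(1), applied to $\delta-\frac89m$ with $\alpha=f$, gives $m\le\frac89m$. So $m=0$, and Lemma 6(2) applies to δ. For (2), use $-\delta$ in the same way.

For (3), let $m=\sup_{i\mathbb R}|\delta|$. The same argument gives $m\le\frac89m+\eta$, so $m\le9\eta\le\frac18$. Both sides of (11) are then at most $9\eta$ in absolute value. For $e(\nu)=\nu^2-\frac14$, the bound (9) gives
$$(Me-f\,De)(i\tau)=\tfrac34-\tau^2-2f(i\tau)\le-\tfrac12 .$$
Apply Lemma 6(2) to $18\eta\,e\pm\delta$, and note that $e\le\frac34$ on $[1/2,1]$. ∎

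**Proof of (A) and (B).** By Proposition 7, any admissible solution of (2) agrees with $a$ on $[1/2,1]$, hence everywhere by analyticity. Existence and the fixed point formula are contained in Proposition 5. ∎

## 6. Proof of (C)

Put $y=(\frac14-\nu^2)/2$, so that $y\ge1/8$ on the imaginary axis. The values $y_\pm$ of $y$ at $\nu\pm1$ satisfy
$$y_++y_-=2y-1,\qquad y_+y_-=y^2+y.\tag{12}$$
Consider the two functions $f_j=\frac56-\frac23\varphi_j(y)$, where
$$\varphi_1=\frac{552y+45y^2}{1352+945y+100y^2},\qquad \varphi_2=\frac{301y+31y^2}{735+527y+62y^2}.$$

Each denominator is positive at $y=-1$ and negative at $y=-2$. So all poles of $f_j$ are at real ν with $|\nu|>3/2$. Also $0\le\varphi_j<1$ for $y\ge0$. Both functions are therefore admissible.

Write either fraction as $\varphi=N/Q$, and set
$$\Delta=Q(y_+)Q(y_-),\qquad U=\Delta\,\frac{\varphi(y_+)-\varphi(y_-)}{y_+-y_-},\qquad V=\Delta\,\big(\varphi(y_+)+\varphi(y_-)\big).$$
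From the definition of $\mathcal R$,
$$9Q\Delta\,\mathcal Rf=Q\,(2\Delta-3V-5U)+N\,(2\Delta+4U).\tag{13}$$
By (12), $\Delta$, $U$ and $V$ are polynomials in $y$. Their coefficients, in increasing powers, are:

| | $\varphi_1$ | $\varphi_2$ |
|---|---|---|
| $\Delta$ | 685464, 2542605, 1267925, 209000, 10000 | 198450, 746325, 405387, 73036, 3844 |
| $U$ | 685464, 109005, −12675 | 198450, 43245, −2325 |
| $V$ | −685464, 2073123, 1271685, 213450, 9000 | −198450, 588015, 401667, 77686, 3844 |

The right side of (13) equals
$$1600\,y^2(1+y)(125y^3+500y^2+375y+1352)\quad\text{for }f_1,$$
$$-3720\,y^2(1+y)(155y^2+806y-21)\quad\text{for }f_2 .$$
For $y\ge1/8$, the first expression is positive, the second is negative, and $Q\Delta>0$. Proposition 7 gives $f_1\le a\le f_2$ on $[1/2,1]$. Direct evaluation gives
$$f_1(0.94034)=0.940341\ldots>0.94034,\qquad f_2(0.9407)=0.940695\ldots<0.9407 .$$
By the signs in Proposition 5, $0.94034<\nu_0<0.9407$. This is (C). ∎

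## 7. Proof of (D)

Strict convexity and Proposition 5 give $a'(\nu_0)<1$. For $\tau\ne0$ we have $\Re a(\nu_0+i\tau)<a(\nu_0)=\nu_0$. By (8), $B$ therefore continues holomorphically across the line $\Re\nu=\nu_0$, except for a simple pole at $\nu_0$. By (C), $\nu_0<1$.

Locally uniformly in $\frac12<\Re\nu<1$,
$$K_\nu(r)e^{r/3}=2^{\nu-1}\Gamma(\nu)\,r^{-\nu}\,(1+O(r))\qquad(r\to0).$$
So the same continuation property holds for
$$\int_0^1r^{-\nu-1/2}q(r)\,dr=\int_1^\infty x^{-\sigma}q(1/x)\,dx,\qquad\sigma=\tfrac32-\nu .$$
In the variable σ, the pole is at $\sigma_0=1-2\theta>0$.

We use the Wiener–Ikehara theorem in the following form. Let $S$ be nondecreasing, and suppose that $\int_1^\infty x^{-\sigma}dS(x)$ converges for $\Re\sigma>\sigma_0>0$. If it continues across the line $\Re\sigma=\sigma_0$ except for a simple pole at $\sigma_0$, then $S(x)\sim Cx^{\sigma_0}$ with $C>0$.

This gives $\int_1^xq(1/y)\,dy\sim Cx^{1-2\theta}$. Since $q$ is monotone, the monotone density theorem yields
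$$q(r)\sim C'r^{2\theta}\qquad(r\to0),$$
with $C'>0$. Lemma 2 completes the proof. ∎

## 8. Remarks

**The characterization is effective.** The function $a$ tends to $1/2$ at infinity in the strip $|\Re\nu|\le3/2$. By Mergelyan's theorem it is a uniform limit of rational functions there. After symmetrizing and adjusting the constant term, we get admissible rational $f$ with arbitrarily small residual $\mathcal Rf$. Proposition 7(3) then certifies θ to any prescribed accuracy by polynomial inequalities in one variable.

**What remains open.** Equation (2) appears to be of discrete Painlevé type. I neither prove nor use this, and I do not know whether θ can be expressed through classical special functions. For three or more integrations the state at a tangency has dimension at least two, so a further idea will be needed.
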